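\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\vE}{\mathcal E}
\newcommand{\vH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bff}{\mathbf f}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\title[Algebraic independence of eigenfunctions]{On the algebraic independence of eigenfunctions of locally symmetric spaces}
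\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study polynomial relations among eigenfunctions of the Laplacian on an irreducible locally symmetric space of noncompact type and finite volume. We prove that nonconstant square-integrable eigenfunctions which are linearly independent are algebraically independent, provided that the highest restricted root has multiplicity one. This covers all Hermitian spaces, in particular complex hyperbolic manifolds, and all spaces attached to split groups, such as $\SL_n(\Z)\backslash\SL_n(\R)/\SO_n$. In the compact case it follows that every positive eigenvalue satisfies the strong Arnold hypothesis, and that the metric is not extremal for any eigenvalue, even within its conformal class.

The proof continues a supposed relation to a bidisc in the complexification of the symmetric space. There the eigenfunctions grow so slowly that their increments converge, at the boundary, to a cocycle with holomorphic dependence on a parameter. A relation would make this cocycle a measurable coboundary, and we show that it is not one.
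\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and statement of results}

This paper concerns the multiplicative behaviour of eigenfunctions of the Laplacian. On a flat torus or a round sphere, a product of eigenfunctions is a finite sum of eigenfunctions, so that polynomial relations are plentiful. The simplest is $\cos^2x+\sin^2x=1$. For a generic metric one has the opposite picture: F\"urst, Hekkelman and Leimbach \cite{FHL} show that linear independence of the monomials of bounded degree in finitely many eigenfunctions holds on an open dense set of metrics. A genericity argument says nothing about a given manifold. We ask what happens for the noncompact counterparts of the sphere: Can eigenfunctions on a locally symmetric space of noncompact type satisfy a polynomial relation?

\subsection{Polynomial relations}

Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and $K$ a maximal compact subgroup. We give $X=G/K$ the metric $ds^2$ defined by the Killing form. Let $\Gamma\subset G$ be an irreducible lattice and $M=\Gamma\backslash X$. We assume the following condition on the Lie algebra $\fg$ of $G$:
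\begin{equation}\label{condition}
\text{\em in some simple factor of $\fg$, the highest restricted root has multiplicity one.}
\end{equation}
It holds for all split algebras, for all algebras of Hermitian type, and for $\mathfrak{so}(p,q)$ with $p,q\geq 2$. The exceptions are listed in \S~\ref{sec:remaining}.

Denote by $\vE$ the space of finite complex linear combinations of solutions of
$$\Delta u=-\lambda u,\qquad u\in L^2(M),\quad \lambda>0 .$$
Different terms may have different eigenvalues, and we do not require them to be eigenfunctions of any other operator.

\begin{theorem}\label{thm:main}
Assume \eqref{condition}. If $u_1,\dots,u_k\in\vE$ are linearly independent, then they are algebraically independent over $\C$.
\end{theorem}

Thus the algebra generated by the eigenfunctions is a polynomial ring. For instance, linearly independent Maass cusp forms for $\SL_n(\Z)$ are algebraically independent for every $n\geq2$. As far as we know, no such result was available for any of these spaces of dimension greater than two. Irreducibility of $\Gamma$ cannot be dropped, since on a product $M_1\times M_2$ the product $u(x)v(y)$ of two eigenfunctions is again an eigenfunction.

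\subsection{Quadratic relations and the metric}

Relations of degree two already have geometric meaning. Let $M$ be a closed manifold and $u_1,\dots,u_m$ a real basis of an eigenspace. The {\em strong Arnold hypothesis} of Colin de Verdi\`ere \cite{CdV} asks that the first variation of the Laplacian, restricted to this eigenspace, can be any symmetric matrix. It says that the multiple eigenvalue splits as an eigenvalue of a symmetric matrix does. Greilhuber and Kepplinger \cite{GK} proved it for multiplicity at most six, and for all metrics outside a set of infinite codimension. It fails on the round sphere $S^3$ and on some other very symmetric spaces.

A second example comes from eigenvalue optimization. By El Soufi and Ilias \cite{ESI}, a metric which is extremal for an eigenvalue, among conformal metrics of the same volume, admits an {\em eigenmap} to a sphere. This is a family of eigenfunctions with that eigenvalue satisfying $\sum u_j^2=1$. On a compact homogeneous space every eigenspace contains such a family.

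\begin{corollary}\label{cor:deform}
Assume \eqref{condition}, and let $M$ be a closed manifold. Then:

a) $M$ admits no nonconstant eigenmap to a sphere.

b) Every positive eigenvalue, whatever its multiplicity, satisfies the strong Arnold hypothesis with respect to volume-preserving conformal deformations.

c) For no $k\geq1$ is $ds^2$ extremal for $\lambda_k$ among conformal metrics of the same volume.
\end{corollary}

Our method also applies to quadratic relations among the differentials.

\begin{theorem}\label{thm:differentials}
Assume \eqref{condition}, and let $u_1,\dots,u_k\in\vE$ be linearly independent. If
$$\sum_{a,b}C_{ab}\,du_a\,du_b=c\,ds^2$$
for a constant symmetric matrix $C$ and a constant $c$, then $C=0$.
\end{theorem}

So $M$ has no isometric immersion in Euclidean space whose coordinates are finite sums of $L^2$ eigenfunctions. These are the immersions of finite type in the sense of Chen \cite{Chen}. For closed $M$ they include, by Takahashi's theorem \cite{Takahashi}, the minimal immersions in spheres. For surfaces of constant negative curvature, minimal immersions in spheres were excluded by Bryant \cite{Bryant}, even locally and by a quite different method.

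\subsection{About the proofs}

An eigenfunction $u$ extends to a holomorphic function $U$ on the complex crown $\Xi$ of $X$, and a polynomial relation extends with it. The highest root gives a hyperbolic plane $\HH$ in $X$, whose complexification is a bidisc $\HH\times\overline{\HH}$ in $\Xi$; here the bar denotes the conjugate complex structure. We restrict $U$ to all $G$-translates of this bidisc. In \S~\ref{sec:complexification} we show that
\begin{equation}\label{intro growth}
\int_{\Gamma\backslash G}|U(g\cdot(p,q))|^2\,dg\ll 1+d(p,q),\qquad p,q\in\HH,
\end{equation}
where $d$ is the hyperbolic distance. Throughout, $A\ll B$ means $A\leq CB$ with a constant $C$ which may depend on $M$ and on the eigenfunctions at hand. The bound \eqref{intro growth} is the only place where \eqref{condition} is used. It rests on an estimate for a radial equation, which we prove first, in \S~\ref{sec:radial}.

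For $\SL_2(\R)$ this growth rate is due to Bernstein and Reznikov \cite{BeRe}, and in rank one to Kr\"otz and Stanton \cite{KS}. Kr\"otz and Opdam \cite{KO} determine the growth of spherical functions at the distinguished boundary of $\Xi$. We work instead at the centre of a face, and give a direct argument.

It follows from \eqref{intro growth} that the increments $U(g\cdot(p,q))-U(g\cdot(i,q))$ have a limit $f_g(p)$ as $q\to\infty$, which is a cocycle for the affine group of $\HH$. A relation among eigenfunctions confines the corresponding curve $f_g:\HH\to\C^k$ to an algebraic hypersurface. In \S~\ref{sec:proof} we compare the two highest homogeneous parts of its equation, in the manner of the theorem of Ostrowski and Kolchin \cite{Kolchin}, and find that a linear combination of the cocycles is a measurable coboundary. This is ruled out by a Liouville argument, of the kind introduced by Garnett \cite{Garnett} for foliations.

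\subsection{The remaining spaces}\label{sec:remaining}

By the tables of multiplicities in \cite[Ch.~X]{Helgason1}, the noncompact simple algebras which fail \eqref{condition} are the complex ones, together with
$$\mathfrak{so}(n,1)\ (n\geq3),\quad \mathfrak{su}^*(2n),\quad \mathfrak{sp}(p,q),\quad \mathfrak e_{6(-26)},\quad \mathfrak f_{4(-20)} .$$
When all factors of $\fg$ are of this kind we prove nothing. In particular this paper does not treat real hyperbolic manifolds of dimension at least three. For them the left side of \eqref{intro growth} grows exponentially in $d(p,q)$, see \cite{KS}, and the limit $f_g$ does not exist.

\section{A logarithmic bound for a radial equation}\label{sec:radial}

Let $\fg=\mathfrak k+\mathfrak p$ be the Cartan decomposition, $\theta$ the Cartan involution, and $\fa\subset\mathfrak p$ a maximal abelian subspace. Let $\Sigma$ be the system of restricted roots, $\Sigma^+$ a positive system, and $m_\beta$ the multiplicity of $\beta$. We fix the highest root $\alpha$ of a simple factor with $m_\alpha=1$, and let $\alpha^\vee\in\fa$ be its coroot, so that $\alpha(\alpha^\vee)=2$. Because $\alpha$ is highest,
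\begin{equation}\label{pairing}
\beta(\alpha^\vee)\in\{0,1\},\qquad \beta\in\Sigma^+,\quad\beta\neq\alpha .
\end{equation}
This holds also for non-reduced root systems. Put
$$\Omega=\{Y\in\fa:|\beta(Y)|<\tfrac\pi2\ \ \forall\beta\in\Sigma\},\qquad
\delta(Y)=\prod_{\beta\in\Sigma^+}|\sin\beta(Y)|^{m_\beta}.$$

\begin{proposition}\label{prop:log}
Let $\Psi\geq0$ be a smooth convex function on $2\Omega$ which satisfies
\begin{equation}\label{radial eq}
\Div(\delta\nabla\Psi)=\lambda\delta\Psi
\end{equation}
wherever $\delta\neq0$. Then
$$\Psi\Big(\frac{\pi-s}2\,\alpha^\vee\Big)\ll\log\frac1s,\qquad 0<s\leq\frac14 .$$
\end{proposition}

\begin{proof}
We use coordinates $Y=\frac{\pi-s}2\alpha^\vee+y$ with $y\in\ker\alpha$. Fix $r>0$ so small that $|\beta(y)|\leq\pi/8$ for $|y|\leq r$ and all roots $\beta$. By \eqref{pairing}, the region $0<s\leq\frac14$, $|y|\leq r$ lies in $2\Omega$. Since $m_\alpha=1$, in this region
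$$\delta=\sin s\cdot\rho(s,y)\,\delta_0(y),\qquad
\delta_0(y)=\prod_{\substack{\beta\in\Sigma^+\\ \beta(\alpha^\vee)=0}}|\sin\beta(y)|^{m_\beta},$$
where $\rho$ is the product over the roots with $\beta(\alpha^\vee)=1$. The function $\rho$ is smooth and positive up to $s=0$. Equation \eqref{radial eq} reads
\begin{equation}\label{radial coords}
|\alpha|^2\,\partial_s(\sin s\,\rho\delta_0\,\partial_s\Psi)
=\sin s\,\big\{\lambda\rho\delta_0\Psi-\Div_y(\rho\delta_0\nabla_y\Psi)\big\}.
\end{equation}

We first bound an average over $y$. (In rank one there is no variable $y$, and the integrals in $y$ are to be omitted.) Let $w=r^2-|y|^2$ and $\chi=\max(w,0)^3$. We claim that
\begin{equation}\label{cutoff}
\Div_y(\rho\delta_0\nabla_y\chi)\geq-C\rho\delta_0\chi .
\end{equation}
Indeed, for $w>0$ we have $\nabla\chi=-6w^2y$ and $\Delta\chi=24w|y|^2-6w^2\dim\ker\alpha$. Also $y\cdot\nabla_y\log(\rho\delta_0)$ is bounded, because $\beta(y)\cot\beta(y)$ is. Hence the left side of \eqref{cutoff} is at least $\rho\delta_0(24r^2w-C_1w^2)$. Since $C_1w^2\leq24r^2w+Cw^3$ for large $C$, the claim follows.

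Define
$$J(s)=\int\Psi\,\rho\delta_0\chi\,dy,\qquad Q(s)=-\sin s\int\partial_s\Psi\,\rho\delta_0\chi\,dy .$$
Multiply \eqref{radial coords} by $\chi$ and integrate by parts twice in $y$. There are no boundary terms, as $\delta_0$ vanishes on the hyperplanes where it may fail to be smooth. Using \eqref{cutoff} and $\Psi\geq0$ we find
$$|\alpha|^2Q'(s)=\sin s\int\Psi\,\big\{\Div_y(\rho\delta_0\nabla_y\chi)-\lambda\rho\delta_0\chi\big\}\,dy\geq-CsJ(s).$$
Therefore $Q(s)\leq C+C\int_s^{1/4}tJ(t)\,dt$. Since $|\partial_s\rho|\ll\rho$, we get
$$-J'(s)\leq\frac{Q(s)}{\sin s}+CJ(s)\leq\frac Cs\Big(1+\int_s^{1/4}tJ(t)\,dt\Big)+CJ(s).$$
A second integration gives
$$J(s)\leq C\log\frac1s+C\int_s^{1/4}\Big(t\log\frac ts+1\Big)J(t)\,dt .$$
Put $J_1(s)=J(s)/\log\frac1s$. As $t\log\frac1t\leq1$ and $\log\frac1t\leq\log\frac1s$, it follows that
$$J_1(s)\leq C+2C\int_s^{1/4}J_1(t)\,dt .$$
By Gronwall's inequality $J_1$ is bounded.

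Finally, convexity gives $2\Psi(s,0)\leq\Psi(s,y)+\Psi(s,-y)$. Integrating against the even weight $\delta_0\chi$, and using that $\rho$ is bounded below, we obtain $\Psi(s,0)\ll J(s)\ll\log\frac1s$.
\end{proof}

\section{Some geometric constructions}\label{sec:geometric}

\subsection{Background on the complex crown}

Let $G_\C$ be the adjoint group of $\fg_\C$, let $X_\C=G_\C/K_\C$, and let $x_0$ be the base point. The crown of Akhiezer and Gindikin \cite{AG} is
$$\Xi=G\exp(i\Omega)\,x_0\subset X_\C .$$
It is a connected $G$-invariant open set, which contains $X$ as a totally real submanifold of half the dimension. In particular, a holomorphic function on $\Xi$ is determined by its restriction to $X$.

Write $\vH=L^2(\Gamma\backslash G)$, taken with the invariant probability measure $dg$. The group $G$ acts unitarily on $\vH$ by $(R(h)\phi)(g)=\phi(gh)$. We need two known results.

\begin{theorem}[Kr\"otz and Schlichtkrull \cite{KSch}]\label{thm:KS}
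Every eigenfunction of $\Delta$ on $X$ extends holomorphically to $\Xi$.
\end{theorem}

\begin{theorem}[Moore \cite{Moore}]\label{thm:Moore}
Every closed noncompact subgroup of $G$ acts ergodically on $\Gamma\backslash G$.
\end{theorem}

For $u\in\vE$ let $U$ be its extension to $\Xi$, which is $\Gamma$-invariant. For $z\in\Xi$ let $\bu(z)$ be the function $g\mapsto U(gz)$ on $\Gamma\backslash G$.

\begin{lemma}\label{lem:vector}
The map $\bu:\Xi\to\vH$ is well defined and holomorphic, and $\bu(hz)=R(h)\bu(z)$ for $h\in G$.
\end{lemma}

\begin{proof}
We may assume that $\Delta u=-\lambda u$. By elliptic regularity, the solutions of this equation on $X$ form a closed subspace of $L^2_{\rm loc}(X)$. The extension map of Theorem~\ref{thm:KS} has closed graph, so it is continuous. Thus for every compact $\omega\subset\Xi$ there is a ball $\omega'\subset X$ such that
$$\sup_{z\in\omega}|U(gz)|^2\ll\int_{\omega'}|u(gx)|^2\,dx$$
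uniformly in $g$. The right side is integrable over $\Gamma\backslash G$. Hence $\bu(z)\in\vH$, and holomorphy follows from dominated convergence and Cauchy's formula. The equivariance is clear.
\end{proof}

\subsection{The bidisc of the highest root}

Choose $E$ in the root space of $\alpha$ with $[E,-\theta E]=\alpha^\vee$. The triple $(\alpha^\vee,E,-\theta E)$ defines a homomorphism $\SL_2(\C)\to G_\C$. It maps $\SL_2(\R)$ into $G$ and $\SO_2(\C)$ into $K_\C$, and its differential takes $\operatorname{diag}(1,-1)$ to $\alpha^\vee$. We use the same letter for an element of $\SL_2(\R)$ and its image in $G$.

The map $h\mapsto(h\cdot i,\,h\cdot(-i))$ identifies $\SL_2(\C)/\SO_2(\C)$ with the set of pairs of distinct points of the Riemann sphere. For $p,q$ in the upper half-plane $\HH$, let $\iota(p,q)\in X_\C$ be the image of the pair $(p,\bar q)$. Then $\iota$ is holomorphic in $p$ and antiholomorphic in $q$, and
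$$\iota(i,i)=x_0,\qquad\iota(hp,hq)=h\,\iota(p,q)\quad\text{for }h\in\SL_2(\R).$$
In particular $\iota(p,p)\in X$.

\begin{lemma}\label{lem:bidisc}
Let $p,q\in\HH$, and define $\tau\in[0,\frac\pi2)$ by $\cosh\frac{d(p,q)}2=1/\cos\tau$. Then
$$\iota(p,q)\in G\exp\Big(\frac{i\tau}2\alpha^\vee\Big)x_0\subset\Xi .$$
\end{lemma}

\begin{proof}
The matrix $\operatorname{diag}(e^{i\tau/2},e^{-i\tau/2})$ acts as multiplication by $e^{i\tau}$, so
$$\exp\Big(\frac{i\tau}2\alpha^\vee\Big)x_0=\iota(ie^{i\tau},ie^{-i\tau}).$$
The distance $d$ between $ie^{i\tau}$ and $ie^{-i\tau}$ satisfies $\cosh d=1+2\tan^2\tau$, so it equals $d(p,q)$. The group $\SL_2(\R)$ is transitive on pairs at a given distance. Finally $\frac\tau2\alpha^\vee\in\Omega$ by \eqref{pairing}.
\end{proof}

We abbreviate $\bu(p,q)=\bu(\iota(p,q))$. Let $B\subset\SL_2(\R)$ be the group of upper triangular matrices with positive diagonal. It acts simply transitively on $\HH$, by affine maps which fix $\infty$. By Theorem~\ref{thm:Moore}, it acts ergodically on $\Gamma\backslash G$.

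\section{Using complexification}\label{sec:complexification}

\subsection{The strategy}

Fix $u\in\vE$. We first prove \eqref{intro growth}. We then use subharmonicity to deduce that $\partial_p\bu(p,q)$ stays bounded as $q$ goes to the boundary, and rotational symmetry to show that it converges. The limit is the derivative of the cocycle.

\subsection{Growth on the bidisc}

\begin{proposition}\label{prop:growth}
The norm $\|\bu(p,q)\|$ depends only on $d(p,q)$, and
$$\|\bu(p,q)\|^2\ll1+d(p,q).$$
\end{proposition}

\begin{proof}
The first statement follows from equivariance. For the second we may assume that $\Delta u=-\lambda u$. Put
$$\Psi(Y)=\|\bu(\exp(iY/2)x_0)\|^2,\qquad Y\in2\Omega .$$
We check the hypotheses of Proposition~\ref{prop:log}.

The function $Z\mapsto\|\bu(\exp(Z/2)x_0)\|^2$ is smooth and plurisubharmonic on the tube $\fa+2i\Omega$, and by unitarity it does not depend on $\re Z$. Hence $\Psi$ is smooth and convex.

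For the differential equation we use the doubling identity of \cite{BeRe,KS}. The function
$$\Theta(Z)=\big\langle\bu(\exp(Z/2)x_0),\,\bu(\exp(-\bar Z/2)x_0)\big\rangle$$
is holomorphic on the same tube, and $\Theta(iY)=\Psi(Y)$. For $Z\in\fa$ it equals $\phi(\exp(Z)x_0)$, where $\phi(x)=\langle\bu(x),\bu(x_0)\rangle$ is a $K$-invariant solution of $\Delta\phi=-\lambda\phi$ on $X$. By the formula for the radial part of the Laplacian \cite[Ch.~II, Prop.~3.9]{Helgason2},
$$\Delta_\fa\Theta+\sum_{\beta\in\Sigma^+}m_\beta\coth\beta(Z)\,\partial_\beta\Theta=-\lambda\Theta,$$
where $\partial_\beta$ is the derivative along the vector dual to $\beta$. This identity persists by analytic continuation, and at $Z=iY$ it becomes \eqref{radial eq}.

By Lemma~\ref{lem:bidisc}, $\|\bu(p,q)\|^2=\Psi(\tau\alpha^\vee)$. With $s=\pi-2\tau$ we have $\sin\frac s2=1/\cosh\frac{d(p,q)}2$, so that $\log\frac1s\leq\frac12d(p,q)$. Proposition~\ref{prop:log} gives the bound for large $d(p,q)$, and continuity gives it for the rest.
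\end{proof}

\subsection{Boundary values of the derivative}

Let $\widehat\HH=\HH\cup\R\cup\{\infty\}$ be the closed disc, and put
$$\bv(p,q)=\im p\cdot\partial_p\bu(p,q).$$

\begin{proposition}\label{prop:boundary}
The map $\bv$ extends to a continuous map $\HH\times\widehat\HH\to\vH$. If $u\neq0$, then $\bv(i,\xi)\neq0$ for every boundary point $\xi$.
\end{proposition}

\begin{proof}
For $h\in\SL_2(\R)$ we have
\begin{equation}\label{equivariance}
R(h)\bv(p,q)=\frac{h'(p)}{|h'(p)|}\,\bv(hp,hq).
\end{equation}
So we may write $\|\bu(p,q)\|^2=N(d)$ and $\|\bv(p,q)\|^2=V(d)$, with $d=d(p,q)$. Since $\bu$ is holomorphic in $p$, the hyperbolic Laplacian of $\|\bu\|^2$ in the variable $p$ is $4\|\bv\|^2$. In polar coordinates this gives
$$\sinh d\cdot N'(d)=4\int_0^dV(t)\sinh t\,dt .$$
The function $q\mapsto\|\bv(i,q)\|^2$ is subharmonic and radial about $i$, so $V$ is nondecreasing. Hence for $d>d_0$,
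$$N'(d)\geq4V(d_0)\,\frac{\cosh d-\cosh d_0}{\sinh d},$$
and therefore $\liminf_{d\to\infty}N(d)/d\geq4V(d_0)$. By Proposition~\ref{prop:growth}, $V$ is bounded.

Now expand in the disc coordinate $\zeta=(q-i)/(q+i)$:
$$\bv(i,q)=\sum_{m\geq0}c_m\bar\zeta^{\,m},\qquad c_m\in\vH .$$
If $h\in\SO_2$ acts by $\zeta\mapsto e^{it}\zeta$, then \eqref{equivariance} gives $R(h)c_m=e^{i(1-m)t}c_m$. Thus the $c_m$ are mutually orthogonal, and $\sum\|c_m\|^2=\sup V<\infty$. It follows that the series converges in $\vH$, uniformly for $|\zeta|\leq1$. For $b\in B$ we have $\bv(bi,q)=R(b)\bv(i,b^{-1}q)$, which gives the continuous extension to $\HH\times\widehat\HH$.

At a boundary point, $\|\bv(i,\xi)\|^2=\sum\|c_m\|^2$. If this vanishes then $\bv\equiv0$, so $\bu(p,q)$ does not depend on $p$. Then $q\mapsto\bu(q,q)=\bu(i,q)$ is antiholomorphic and has constant norm, so it is constant. This says that $\bu(x_0)$ is invariant under $\SL_2(\R)$. By Theorem~\ref{thm:Moore} the function $u$ is constant. Since $\vE$ is orthogonal to the constants, $u=0$.
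\end{proof}

\subsection{The cocycle}\label{sec:cocycle}

Integrating in $p$, we see from Proposition~\ref{prop:boundary} that the limit
$$\bff(p)=\lim_{q\to\infty}\big(\bu(p,q)-\bu(i,q)\big)$$
exists in $\vH$, locally uniformly in $p$. It is holomorphic and depends linearly on $u$, and
$$\bff(i)=0,\qquad\im p\cdot\bff'(p)=\bv(p,\infty).$$
Because $B$ fixes $\infty$, we have $R(b)\bff(p)=\bff(bp)-\bff(bi)$ for $b\in B$.

We need a pointwise version. Choose $q_n\to\infty$ so quickly that the errors are summable in $L^2(\Gamma\backslash G\times D)$ for every compact $D\subset\HH$. Then for almost every $g$ the holomorphic functions
\begin{equation}\label{approximants}
f_{n,g}(p)=U(g\,\iota(p,q_n))-U(g\,\iota(i,q_n))
\end{equation}
converge in $L^2_{\rm loc}(\HH)$, hence locally uniformly, to a holomorphic function $f_g(p)$. The function $g\mapsto f_g(p)$ represents $\bff(p)$. By Cauchy's estimates, the supremum of any derivative of $f_g$ over a compact subset of $\HH$ is square integrable in $g$. For each $b\in B$ we have, for almost every $g$ and all $p$,
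\begin{equation}\label{cocycle}
f_{gb}(p)=f_g(bp)-f_g(bi).
\end{equation}

\begin{lemma}\label{lem:not coboundary}
Let $u\neq0$. There is no measurable function $\varphi:\Gamma\backslash G\to\C$ such that, for each $b\in B$,
$$\varphi(gb)=\varphi(g)+f_g(bi)\quad\text{for almost every }g .$$
\end{lemma}

\begin{proof}
Suppose that $\varphi$ exists. Let $\eta\in C_c^\infty(\C)$, and consider
$$I(p)=\int_{\Gamma\backslash G}\eta\big(\varphi(g)+f_g(p)\big)\,dg .$$
Writing $p=bi$, we get $I(p)=\int\eta(\varphi(gb))\,dg=\int\eta(\varphi(g))\,dg$. So $I$ is constant.

The derivatives of $\eta$ are bounded, so the bounds on $f_g$ allow us to differentiate twice under the integral sign. Apply the Euclidean Laplacian at $p=i$. Since $f_g$ is holomorphic and $f_g(i)=0$, we find
$$\int_{\Gamma\backslash G}(\Delta\eta)(\varphi(g))\,|f_g'(i)|^2\,dg=0 .$$
Thus the image under $\varphi$ of the measure $|f'_g(i)|^2dg$ is a finite measure on $\C$ which is harmonic as a distribution. Its Fourier transform is continuous and vanishes away from the origin, so the measure is zero. Hence $\bv(i,\infty)=\bff'(i)=0$, contrary to Proposition~\ref{prop:boundary}.
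\end{proof}

\section{Polynomial relations: Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $u_1,\dots,u_k\in\vE$ be linearly independent. We now write $U=(U_1,\dots,U_k)$ and
$$f_g=(f_{1,g},\dots,f_{k,g}):\HH\to\C^k,$$
using a single sequence $q_n$ for all the components.

\subsection{The limiting curves}

\begin{proposition}\label{prop:dense}
For almost every $g$, no nonzero polynomial vanishes on the curve $f_g(\HH)$.
\end{proposition}

\begin{proof}
Let $I^d_g$ be the space of polynomials $Q$ of degree at most $d$ with $Q\circ f_g\equiv0$. It is the null space of the nonnegative Hermitian form $\int_D|Q(f_g(p))|^2$, where $D\subset\HH$ is a fixed closed disc. So $I^d_g$ depends measurably on $g$. By \eqref{cocycle}, for each $b\in B$ and almost every $g$,
\begin{equation}\label{translate}
Q\in I^d_g\quad\Longleftrightarrow\quad Q\big(\,\cdot+f_g(bi)\big)\in I^d_{gb}.
\end{equation}
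By ergodicity, $\dim I^d_g$ is constant almost everywhere.

Suppose that this constant is positive for some $d$, and take the least such $d$. Then $d\geq1$. Since $I^{d-1}_g=0$, an element of $I^d_g$ is determined by its homogeneous part of degree $d$. A translation does not change that part. So by \eqref{translate} and ergodicity, these homogeneous parts form a space which is the same for almost all $g$. Fix a nonzero element $P_d$ of it. For almost every $g$ there is then a unique polynomial
$$Q_g=P_d+S_g+(\text{terms of degree at most }d-2)\in I^d_g,$$
with $S_g$ homogeneous of degree $d-1$, and it depends measurably on $g$.

By uniqueness and \eqref{translate}, $Q_{gb}=Q_g(\,\cdot+f_g(bi))$. Comparing terms of degree $d-1$ gives
\begin{equation}\label{subleading}
S_{gb}=S_g+\sum_{j=1}^kf_{j,g}(bi)\,\partial_jP_d .
\end{equation}
Not all of the $\partial_jP_d$ vanish. So there is a linear functional $\Lambda$ on forms of degree $d-1$ for which the numbers $a_j=\Lambda(\partial_jP_d)$ are not all zero. Then $u=\sum a_ju_j$ is a nonzero element of $\vE$, and its cocycle is $\sum a_jf_{j,g}$. By \eqref{subleading}, the function $\varphi(g)=\Lambda(S_g)$ has the property excluded by Lemma~\ref{lem:not coboundary}. This is a contradiction.
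\end{proof}

\subsection{Passing a relation to the limit}

Suppose that $P(u_1,\dots,u_k)=0$ on $M$ for a polynomial $P\neq0$. Then $P(U)=0$ on $\Xi$. Take any $g$ for which the functions \eqref{approximants} converge and Proposition~\ref{prop:dense} applies, and put
$$Q_n(x)=\kappa_n\,P\big(x+U(g\,\iota(i,q_n))\big),\qquad x\in\C^k .$$
Here $\kappa_n>0$ is chosen so that the vector of coefficients of $Q_n$ has length one. We have $Q_n(f_{n,g}(p))=0$ for all $p\in\HH$. A subsequence of $Q_n$ converges to a nonzero polynomial $Q$, and then $Q\circ f_g\equiv0$. This contradicts Proposition~\ref{prop:dense}, and proves Theorem~\ref{thm:main}. \qed

\section{Products of differentials: Proof of Theorem~\ref{thm:differentials}}

\subsection{The relation on the bidisc}

Pull the relation back to $\HH$ by the map $p\mapsto g\,\iota(p,p)$. The metric $ds^2$ becomes a fixed multiple of $|dp|^2/(\im p)^2$. Compare the coefficients of $dp\,d\bar p$, and extend the resulting identity from the diagonal by holomorphy in $p$ and $\bar q$. With $U_a=U_a(g\,\iota(p,q))$ and a constant $c'$, we obtain
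$$\sum_{a,b}C_{ab}\,\partial_pU_a\;\partial_{\bar q}U_b=\frac{c'}{(p-\bar q)^2}.$$
Put $\bw_b(p,q)=\im q\cdot\partial_{\bar q}\bu_b(p,q)$. Then, as functions on $\Gamma\backslash G$,
\begin{equation}\label{bilinear}
\sum_{a,b}C_{ab}\,\bv_a(p,q)\,\bw_b(p,q)=c'\,\frac{\im p\,\im q}{(p-\bar q)^2}.
\end{equation}

The complex conjugate of $\bw_b(p,q)$ is $\bv(q,p)$ for the function $\bar u_b\in\vE$. So by Proposition~\ref{prop:boundary}, the map $p\mapsto\bw_b(p,i)$ is continuous on $\widehat\HH$. Let $W_b=\bw_b(0,i)$. By linearity, the same proposition shows that $W_1,\dots,W_k$ are linearly independent in $\vH$.

\subsection{Separating the two ends}

Fix $p$, take $q=in$, and let $n\to\infty$. Let $h_n\in B$ be the dilation by $n$. Then
$$\bv_a(p,in)\to\im p\cdot\bff_a'(p),\qquad\bw_b(p,in)=R(h_n)\bw_b(p/n,i),$$
and so $\bw_b(p,in)-R(h_n)W_b\to0$ in $\vH$. The right side of \eqref{bilinear} tends to zero. Writing $W=(W_1,\dots,W_k)$ and using the Cauchy--Schwarz inequality, we find that for every $p$,
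\begin{equation}\label{orthogonal}
f_g'(p)\cdot CW(gh_n)\to0\quad\text{in }L^1(\Gamma\backslash G),
\end{equation}
where the dot is the standard bilinear form on $\C^k$.

By Proposition~\ref{prop:dense}, for almost every $g$ the curve $f_g$ lies in no hyperplane, so the vectors $f'_g(p)$ span $\C^k$. Let $p_1,p_2,\dots$ be dense in $\HH$. Given $\epsilon>0$, there are therefore $L$ and $\sigma>0$ such that, outside a set of $g$ of measure at most $\epsilon$,
$$\sum_{l\leq L}|f_g'(p_l)\cdot x|\geq\sigma|x|\qquad\text{for all }x\in\C^k .$$
Together with \eqref{orthogonal}, this shows that $CW(gh_n)\to0$ in measure. But the distribution of $CW(gh_n)$ does not depend on $n$. Hence $CW=0$, and since the $W_b$ are linearly independent, $C=0$. \qed

\appendix
\section{Conformal deformations: Proof of Corollary~\ref{cor:deform}}

Let $n=\dim M$, and let $u_1,\dots,u_m$ be a real orthonormal basis of the eigenspace of $\lambda>0$. By Theorem~\ref{thm:main}, the constant function $1$ and the products $u_au_b$ with $a\leq b$ are linearly independent. An eigenmap would give a relation $\sum C_{ab}u_au_b=1$, so part (a) follows.

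For a smooth real function $\psi$ of mean zero, consider the metrics $\kappa(t)e^{2t\psi}ds^2$, where $\kappa(t)=1+O(t^2)$ is chosen to keep the volume fixed. By analytic perturbation theory, the eigenvalues issuing from $\lambda$ form $m$ analytic branches. Their derivatives at $t=0$ are the eigenvalues of the matrix
$$A(\psi)_{ab}=\int_M\psi\,\big\{(n-2)\nabla u_a\cdot\nabla u_b-n\lambda u_au_b\big\}
=\int_M\psi\,\mathcal L(u_au_b),$$
where $\mathcal L=\frac{n-2}2\Delta-2\lambda$. Here we used $2\nabla u_a\cdot\nabla u_b=\Delta(u_au_b)+2\lambda u_au_b$.

Part (b) is the assertion that $\psi\mapsto A(\psi)$ maps onto the real symmetric matrices. If it did not, there would be a symmetric $C\neq0$ such that $\mathcal L(\sum C_{ab}u_au_b)$ is orthogonal to every $\psi$ of mean zero, and is therefore constant. The operator $\mathcal L$ is injective, and maps the constants onto the constants. So $\sum C_{ab}u_au_b$ would be constant, which is impossible.

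For part (c), recall that extremality in the sense of \cite{ESI} requires the two one-sided derivatives of $\lambda_k$, along each such deformation, to have product at most zero. By (b) we may choose $\psi$ so that $A(\psi)$ is the identity matrix. Then every $\lambda_k$ equal to $\lambda$ is differentiable at $t=0$ with derivative $1$, so the metric is not extremal for it. \qed

\end{document}
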